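\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dv}{div}

\title[Boundary driven nongradient exclusion processes]{Static large deviations of boundary driven nongradient exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the stationary measure of a boundary driven speed change exclusion process, in any dimension and with no gradient condition, gives each single configuration the weight $\exp\{-N^d(V+o(1))\}$. Here $V$ is the quasi potential evaluated at that configuration, and the error is uniform. The static large deviation principle follows.
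\end{abstract}

\maketitle

\section{Introduction}

A lattice gas in contact with reservoirs at different densities settles in a stationary state which is unknown, apart from a few solvable cases. The macroscopic fluctuation theory \cite{MFT} predicts that the large deviations of its density are governed by the quasi potential of Freidlin and Wentzell \cite{FW}.

For the one dimensional simple exclusion process, Derrida, Lebowitz and Speer \cite{DLS} computed the static functional, and Bertini et al.\ \cite{BDGJL} identified it with the quasi potential. Bodineau and Giacomin \cite{BG} gave a dynamical proof. Using the dynamical principle of \cite{FLM}, Farfan \cite{Far} completed their argument and extended it to a one parameter family of models on a cylinder of any dimension. Later works treat a reaction-diffusion model \cite{FLT} and the one dimensional process in weak contact with reservoirs \cite{BEL,LV}.

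In all these models the current is a discrete gradient, an algebraic condition which generic rates violate. Without it, dynamical large deviations are known on the torus, by Quastel \cite{Q95} and by Bertini, Faggionato and Gabrielli \cite{BFG}, and there are laws of large numbers in the presence of reservoirs (see \cite{KLO}). We know of no static large deviation principle for a nongradient boundary driven system.

We improve the theorem of \cite{Far} in two directions. First, we remove the gradient condition: we treat all positive, local, translation invariant nearest neighbour exchange rates which are reversible for the Bernoulli measures. We also allow any bounded Lipschitz domain, a weak external field of any strength, and reservoirs acting at any rate much larger than $N$.

Second, we strengthen the conclusion. A large deviation principle for the density does not say how the mass is shared among the exponentially many configurations with a given profile. We determine the weight of each of them at exponential order. As far as we know, in dimension $d\ge2$ this is new even for the simple exclusion process. It implies that every large deviation principle for independent spins, taken jointly with the density, transfers to the stationary state. It also shows that the quasi potential is the sum of a local term and a weakly continuous functional. In particular it is continuous in $L^2$ at every profile, which was proved in \cite{Far} at the stationary one.

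The proof does not use the embedded Markov chain of \cite{FW,BG,Far}. For the upper bound we condition the stationary process on its final configuration and estimate the entropy of the resulting law. For the lower bound we use the exponential tilt of \cite{KOV}, and then pass from sets of configurations to single ones by a concentration estimate for the logarithm of the stationary density. That estimate combines Herbst's argument with the device, due to Moser \cite{Mos}, of testing an equation against powers of its solution. The currents are handled through a dual form of Varadhan's theorem on closed forms \cite{Var,FUY}. The convergence of the entropy at local equilibrium goes back to Kosygina \cite{Kos} and, for stationary open systems, to Bahadoran \cite{Bah}. The interpolations with the stationary profile are in the spirit of \cite{FLM,Far}.

We do not treat rates reversible for interacting Gibbs measures, as in \cite{VY,BFG}, and we obtain no rate of convergence.

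\section{Notation and Results}

\subsection{Boundary driven exclusion processes}

Let $1\le d_0\le d$, let $\bb A=\bb R^{d_0}\times\bb T^{d-d_0}$, and let $\Omega\subset\bb A$ be a nonempty bounded open set with Lipschitz boundary. Fix a Lipschitz function $b:\bb A\to(0,1)$, bounded away from $0$ and $1$, and a bounded continuous field $E:\bb A\to\bb R^d$.

Let $\Omega_N$ be the set of $x\in\bb Z^{d_0}\times(\bb Z/N\bb Z)^{d-d_0}$ with $x/N\in\Omega$, and let $X_N=\{0,1\}^{\Omega_N}$. Let $\Gamma_N$ be the set of sites of $\Omega_N$ with a neighbour outside $\Omega_N$, so that $|\Gamma_N|=O(N^{d-1})$. We write $(x,i)$ for the bond $\{x,x+e_i\}$ and $\mc B_N$ for the set of bonds contained in $\Omega_N$. If $a$ is a bond, $\eta^a$ is obtained from $\eta$ by exchanging the occupations at its ends. If $a$ is a site, $\eta^a$ is obtained by flipping $\eta(a)$. We set $\nabla_af(\eta)=f(\eta^a)-f(\eta)$, and call $f$ \emph{odd under $a$} if $f(\eta^a)=-f(\eta)$. Translations are denoted by $\tau_x$.

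Fix strictly positive local functions $c_1,\dots,c_d$ on $\{0,1\}^{\bb Z^d}$ such that $c_i$ does not depend on $\eta(0),\eta(e_i)$. For $a=(x,i)\in\mc B_N$ put $c_a=\tau_xc_i$. Within a fixed distance of $\Gamma_N$ we let instead $c_a$ be any function which does not depend on $\eta(x),\eta(x+e_i)$ and has values in a fixed compact subset of $(0,\infty)$. Let $\kappa_N/N\to\infty$. The generator is $\mc L_N=\sum_{a\in\mc B_N\cup\Gamma_N}r_a\nabla_a$, where
\begin{align*}
r_a(\eta)&=N^2c_a(\eta)\exp\big\{N^{-1}E_i(x/N)[\eta(x)-\eta(x+e_i)]\big\}, && a=(x,i)\in\mc B_N,\\
r_x(\eta)&=\kappa_N\big\{b(x/N)[1-\eta(x)]+[1-b(x/N)]\eta(x)\big\}, && x\in\Gamma_N .
\end{align*}
Every site is joined to $\Gamma_N$ by a segment in the direction $e_1$, so the process is irreducible. We denote by $\mu_N$ its stationary measure and by $\bb P_m$ its law when the initial distribution is $m$.

We write $m[f]$ for expectations and $H(\cdot|\cdot)$ for the relative entropy. Constants $C$ may depend on the data above and on the parameters shown as subscripts. The integer $N$ is always large enough.

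\subsection{Hydrostatics}

Let $\nu_r$ be the Bernoulli measure of density $r$ on $\{0,1\}^{\bb Z^d}$, and let $\chi(r)=r(1-r)$. For $d$-tuples of functions put $\<\omega,\omega'\>_r=\sum_i\nu_r[\omega_i\omega_i']$, with norm $\|\cdot\|_r$, and $(c\omega)_i=c_i\omega_i$. For $p\in\bb R^d$ and a local function $f$, let
$$
w^p_i=p_i[\eta(0)-\eta(e_i)],\qquad(\dd f)_i=\sum_x\nabla_{(0,i)}\tau_xf .
$$
The mobility $\sigma$ and the diffusivity $D$ are the symmetric matrices given by
$$
p\cdot\sigma(r)p=\inf_f\<c(w^p+\dd f),w^p+\dd f\>_r,\qquad\sigma(r)=2\chi(r)D(r).
$$
We use two known facts, both recalled in \cite[Section 1.1]{FGW}.
\begin{itemize}
\item[\bf(D1)] $D$ extends smoothly to $[0,1]$ \cite{Ber}, and $C^{-1}\le D\le C$.
\item[\bf(D2)] For each $\delta>0$ there are local functions $F=(F_1,\dots,F_d)$ such that $\omega^p=w^p+\dd(p\cdot F)$ satisfies $\<c\omega^p,\omega^p\>_r\le p\cdot\sigma(r)p+\delta^2|p|^2$ for all $p$ and all $r\in[0,1]$ \cite[Lemma 2.1]{FUY}. We call $F$ a \emph{$\delta$-corrector}.
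\end{itemize}

Let $\bb D$ be the set of measurable $\rho:\Omega\to[0,1]$ with the weak topology of $L^2(\Omega)$. It is compact and metrizable. We regard a configuration as the step function $\pi^N(\eta)\in\bb D$ given by $\pi^N(\eta)(u)=\eta(\lfloor Nu\rfloor)$, with $\eta=0$ outside $\Omega_N$. A sequence of probability measures $m_N$ on $X_N$ \emph{concentrates on} $\rho$ if $\pi^N\to\rho$ in $m_N$-probability.

The macroscopic current is $j(\rho)=-D(\rho)\nabla\rho+\sigma(\rho)E$. We shall see that there is a unique $\bar\rho\in\bb D$ with $\bar\rho-b\in H^1_0(\Omega)$ and $\dv j(\bar\rho)=0$, and that $\mu_N$ concentrates on $\bar\rho$.

\subsection{Dynamical and Statical Large Deviations}

Let $\mc E_T$ be the set of continuous paths $\rho:[0,T]\to\bb D$ with $\rho-b\in L^2([0,T],H^1_0(\Omega))$. Write $\<\cdot,\cdot\>$ for the product of $L^2(\Omega)$ and $\iint$ for the integral over $[0,T]\times\Omega$. For a test function $G\in C_c^\infty([0,T]\times\Omega)$ and $\rho\in\mc E_T$, let
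\begin{align*}
\ell_G(\rho)&=\<\rho_T,G_T\>-\<\rho_0,G_0\>-\int_0^T\<\rho_t,\partial_tG_t\>\,dt,\\
J_{G,T}(\rho)&=\ell_G(\rho)-\iint j(\rho)\cdot\nabla G-\frac12\iint\nabla G\cdot\sigma(\rho)\nabla G .
\end{align*}
The dynamical functional is $I_T(\rho)=\sup_GJ_{G,T}(\rho)$, and the quasi potential is
$$
V(\vartheta)=\inf\{I_T(\rho):\ T>0,\ \rho\in\mc E_T,\ \rho_0=\bar\rho,\ \rho_T=\vartheta\},\qquad\vartheta\in\bb D .
$$
Finally, let $S(\rho)=\int_\Omega\mathfrak s(\rho)\,du$, where $\mathfrak s(r)=-r\log r-(1-r)\log(1-r)$.

\begin{theorem}\label{main}
The functional $V+S$ is finite and weakly continuous on $\bb D$, and
$$
\lim_{N\to\infty}\ \max_{\eta\in X_N}\Big|\frac1{N^d}\log\mu_N(\eta)+V(\pi^N(\eta))\Big|=0 .
$$
\end{theorem}

Since $S$ is continuous in the $L^2$ norm, so is $V$. The main consequence is the following.

\begin{theorem}\label{ldp}
Under $\mu_N$, the density $\pi^N$ satisfies a large deviation principle on $\bb D$ with speed $N^d$ and good rate function $V$.

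More generally, let $Y_N$ be maps from $X_N$ to a Polish space. Assume that, under the uniform measure on $X_N$, the pair $(\pi^N,Y_N)$ satisfies a large deviation principle with speed $N^d$ and good rate function $K$. Then it satisfies one under $\mu_N$, with rate function $K(\rho,y)+V(\rho)+S(\rho)-|\Omega|\log2$.
\end{theorem}

The model of \cite{Far} is the case $\Omega=(-1,1)\times\bb T^{d-1}$, $E=0$, $\kappa_N=N^2$, $c_i=1+\alpha[\eta(-e_i)+\eta(2e_i)]$ with $\alpha>-1/2$, and $b$ independent of $u_1$ near $\partial\Omega$. There $D(r)=1+2\alpha r$, and $I_T$ is the functional of \cite[Section 4.1]{Far}. The atomic empirical measure used there is uniformly close to $\pi^N(\eta)\,du$. Thus the first assertion of Theorem \ref{ldp} contains the main theorem of \cite{Far}.

\section{The Hydrodynamic Equation}

For $\rho\in\mc E_T$ and a square integrable vector field $Y$, we write $\partial_t\rho+\dv Y=0$ if $\ell_G(\rho)=\iint Y\cdot\nabla G$ for all test functions $G$. In that case $\partial_t\rho\in L^2([0,T],H^{-1}(\Omega))$. Hence $t\mapsto\rho_t$ is continuous in the $L^2$ norm, and the usual chain rule holds. We call $\rho$ a \emph{weak solution} if $\partial_t\rho+\dv j(\rho)=0$.

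\subsection{Weak solutions}

A stationary solution $\bar\rho$ exists. Indeed, extend $D$ and $\sigma$ by constants outside $[0,1]$. To $v\in L^2(\Omega)$ associate the solution $\rho\in b+H_0^1(\Omega)$ of $\dv(D(v)\nabla\rho-\sigma(v)E)=0$. This map is continuous on $L^2$ and has range bounded in $H^1$, so it has a fixed point by Schauder's theorem. Testing with $(\rho-1)^+$ and $\rho^-$ shows that the fixed point has values in $[0,1]$.

The next estimate uses a test function familiar from uniqueness proofs for quasilinear equations (cf.\ \cite{BGM}).

\begin{lemma}\label{stab}
Let $\rho,\rho'\in\mc E_T$ and let $k,z$ be square integrable vector fields with
$$
\partial_t\rho+\dv\big(j(\rho)+\sigma(\rho)k+z\big)=0,\qquad\partial_t\rho'+\dv\big(j(\rho')+\sigma(\rho')k\big)=0 .
$$
Put $v=\rho-\rho'$. For $0<\ve\le1$ and $t\le T$,
\begin{multline*}
\|v_t\|_1+\frac\ve C\int_0^t\big\|\log(1+|v_s|/\ve)\big\|_2^2\,ds\le\|v_0\|_1+|\Omega|\,\ve\log(1+1/\ve)\\
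+C\ve\iint\big(1+|\nabla\rho'|^2+|k|^2\big)+\frac C\ve\iint|z|^2 .
\end{multline*}
In particular, the $L^1$ distance between two weak solutions does not increase.
\end{lemma}

\begin{proof}
Let $\Theta(r)=|r|-\ve\log(1+|r|/\ve)$, so that $\Theta'(0)=0$ and $\Theta''(r)=\ve(\ve+|r|)^{-2}$. The difference of the two currents is $-D(\rho)\nabla v+R$, where $|R|\le C|v|(1+|\nabla\rho'|+|k|)+|z|$ by (D1). By the chain rule and Young's inequality,
$$
\frac d{dt}\int_\Omega\Theta(v)\le-\frac1C\int_\Omega\Theta''(v)|\nabla v|^2+C\int_\Omega\Theta''(v)|R|^2 .
$$
We have $\Theta''(v)v^2\le\ve$, $\Theta''\le1/\ve$ and $\Theta''(v)|\nabla v|^2=\ve|\nabla\log(1+|v|/\ve)|^2$. Apply Poincar\'e's inequality and integrate in time. For the last assertion take $k=z=0$ and let $\ve\downarrow0$.
\end{proof}

\begin{lemma}\label{pos}
If $\rho$ is a weak solution and $0<\tau<T$, then $\rho_\tau$ is bounded away from $0$ and $1$. In particular, so is $\bar\rho$.
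\end{lemma}

\begin{proof}
Write $j(\rho)=-A\nabla\rho+\rho B$, with $A=D(\rho)$ and $B$ bounded. Take a smooth concave nondecreasing function $\phi$ such that $\phi(r)=r$ near $0$ and $\phi$ is constant on $[\inf b,\infty)$. Extend $v=\phi(\rho)$ by $\phi(1)$, and $A$ by the identity, outside $\Omega$. Then $v_t\in H^1_{\rm loc}(\bb A)$ for almost every $t$. For $0\le\zeta\in C_c^\infty(\bb A)$ the function $\phi'(\rho_t)\zeta$ is in $H_0^1(\Omega)$, so
$$
\frac d{dt}\int v\zeta=\int\big(-A\nabla v+\phi'(\rho)\rho B\big)\cdot\nabla\zeta+\int|\phi''(\rho)|\,\zeta\,\big(A\nabla\rho-\rho B\big)\cdot\nabla\rho .
$$
Since $|\phi''(r)|r^2\le C\phi(r)$, the last integral is at least $-C\int v\zeta$. Since $r\phi'(r)\le\phi(r)$, we conclude that $\partial_tv\ge\dv(A\nabla v-v\tilde B)-Cv$ on $(0,T)\times\bb A$, with $\tilde B$ bounded.

Lift $v$ to $\bb R^d$. By the weak Harnack inequality \cite[Theorem 1.2]{Tru}, the essential infimum of such a bounded nonnegative supersolution on an interior cylinder is at least a constant times its integral over an earlier cylinder. As $v=\phi(1)>0$ outside $\Omega$, the profile $\rho_\tau$ is bounded away from $0$. The same argument applies to $1-\rho$.
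\end{proof}

\subsection{Energy estimates}

\begin{lemma}\label{relax}
Let $T\ge3$, $\rho\in\mc E_T$ and $\partial_t\rho+\dv(j(\rho)+z)=0$. With $Z=\iint|z|^2$,
$$
\iint|\nabla\rho|^2\le C(T+Z),\qquad\frac1T\int_0^T\|\rho_t-\bar\rho\|_2^2\,dt\le\frac{C(1+Z)}{(\log T)^2}.
$$
In particular, $\bar\rho$ is the only stationary solution.
\end{lemma}

\begin{proof}
For the first bound, test the equation with $\rho-b$. For the second, apply Lemma \ref{stab} with $\rho'=\bar\rho$, $k=0$ and $\ve=T^{-1/2}$. By concavity, $\log(1+|v|\sqrt T)\ge|v|\log(1+\sqrt T)$ for $|v|\le1$.
\end{proof}

\section{The Rate Functions}

\subsection{The functional $I_T$}

By Riesz's theorem, for $\rho\in\mc E_T$,
\begin{equation}\label{riesz}
I_T(\rho)=\min\Big\{\frac12\iint k\cdot\sigma(\rho)k:\ \partial_t\rho+\dv\big(j(\rho)+\sigma(\rho)k\big)=0\Big\},
\end{equation}
where $\min\emptyset=\infty$. If $\rho$ is bounded away from $0$ and $1$, the minimizer is the gradient of a function in $L^2([0,T],H^1_0(\Omega))$. It follows from \eqref{riesz} that $I_T$ is subadditive under concatenation and vanishes exactly on weak solutions. Moreover, paths with finite $I_T$ are continuous in the $L^2$ norm, and Lemma \ref{relax} applies to them with $Z\le CI_T(\rho)$.

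\begin{lemma}\label{blend}
Let $I_T(\rho)<\infty$, let $k$ be the minimizer in \eqref{riesz}, and put $\mathfrak e(t)=1+\|\nabla\rho_t\|_2^2+\int_\Omega k_t\cdot\sigma(\rho_t)k_t$. For a Lipschitz function $\alpha:[0,T]\to[0,1]$, the path $\tilde\rho=(1-\alpha)\rho+\alpha\bar\rho$ satisfies
$$
I_T(\tilde\rho)\le I_T(\rho)+C\int_{\{\alpha>0\}}\Big\{\sqrt\alpha\;\mathfrak e(t)+\frac{\dot\alpha^2}{\alpha^{3/2}}\|\rho_t-\bar\rho\|_2^2\Big\}dt .
$$
\end{lemma}

\begin{proof}
Integrating in the direction $e_1$, we find $Y_t$ with $\dv Y_t=\rho_t-\bar\rho$ and $\|Y_t\|_2\le C\|\rho_t-\bar\rho\|_2$. Then $\partial_t\tilde\rho+\dv(j(\tilde\rho)+z+z')=0$, where
$$
z=(1-\alpha)\sigma(\rho)k,\qquad z'=(1-\alpha)j(\rho)+\alpha j(\bar\rho)-j(\tilde\rho)+\dot\alpha Y .
$$
As $|\tilde\rho-\rho|\le\alpha$, we have $|z'|\le C\alpha(1+|\nabla\rho|+|\nabla\bar\rho|)+|\dot\alpha||Y|$. By the concavity of $\chi$, Lemma \ref{pos} and (D1),
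$$
\sigma(\tilde\rho)\ge\alpha/C,\qquad\sigma(\tilde\rho)\ge(1-\alpha)(1+C\alpha)^{-1}\sigma(\rho).
$$
Hence, where $\alpha>0$,
\begin{align*}
(z+z')\cdot\sigma(\tilde\rho)^{-1}(z+z')&\le(1+\alpha^{1/2})\,z\cdot\sigma(\tilde\rho)^{-1}z+(1+\alpha^{-1/2})\,z'\cdot\sigma(\tilde\rho)^{-1}z'\\
&\le(1+C\sqrt\alpha)\,k\cdot\sigma(\rho)k+C\alpha^{-3/2}|z'|^2 .
\end{align*}
For almost every time at which $\alpha=0$ we have $z'=0$ and $\tilde\rho=\rho$. Now use \eqref{riesz}.
\end{proof}

\subsection{The statical rate function}

A long path of bounded cost may be assumed to start from $\bar\rho$, at a small price.

\begin{proposition}\label{long}
For $T\ge3$ and $\rho\in\mc E_T$,
$$
V(\rho_T)\le I_T(\rho)+C\,\frac{1+I_T(\rho)}{\log T}.
$$
\end{proposition}

\begin{proof}
Let $\lambda=1/\log T$ and $0\le s\le T-1$. Apply Lemma \ref{blend} on $[s,T]$ with $\alpha(t)=[(1-(t-s)/\lambda)^+]^4$. The resulting path joins $\bar\rho$ to $\rho_T$, and $\dot\alpha^2\alpha^{-3/2}=16\lambda^{-2}$ where $\alpha>0$. Hence
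$$
V(\rho_T)\le I_T(\rho)+C\int_s^{s+\lambda}\big\{\mathfrak e(t)+\lambda^{-2}\|\rho_t-\bar\rho\|_2^2\big\}dt .
$$
Average over $s$ and apply Lemma \ref{relax}.
\end{proof}

\section{Entropy Estimates}

\subsection{Dirichlet forms}

For a continuous $\gamma:\overline\Omega\to(0,1)$, let $\nu_\gamma$ be the product measure on $X_N$ with $\nu_\gamma[\eta(x)]=\gamma(x/N)$. Write $\nu=\nu_b$, and put
$$
\mc D_\gamma(\psi)=N^2\sum_{a\in\mc B_N}\nu_\gamma[(\nabla_a\psi)^2]+\kappa_N\sum_{x\in\Gamma_N}\nu_\gamma[(\nabla_x\psi)^2],\qquad\mc F(m)=N^{-d}\mc D_b\big(\sqrt{m/\nu}\big).
$$
Note that $0\le H(m|\nu)\le CN^d$ for every probability measure $m$. As $|\nabla_a\sqrt\nu|\le C\sqrt\nu/N$ for bonds $a$,
\begin{equation}\label{flat}
N^{2-d}\sum_{a\in\mc B_N}\sum_\eta\big(\nabla_a\sqrt m(\eta)\big)^2\le C(1+\mc F(m)).
\end{equation}
If $v_a$ is odd under $a$, then $m[v_a]=-\frac12\sum_\eta v_a\nabla_am$. By Schwarz's inequality,
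\begin{equation}\label{odd}
|m[v_a]|^2\le m[v_a^2]\sum_\eta(\nabla_a\sqrt m)^2 ,
\end{equation}
and therefore
\begin{equation}\label{ibp}
N^{1-d}\Big|\sum_{a\in\mc B_N}m[v_a]\Big|\le C(1+\mc F(m))^{1/2}\Big(N^{-d}\sum_{a\in\mc B_N}m[v_a^2]\Big)^{1/2}.
\end{equation}
Suppose that $\nabla_xg=0$ for $x\in\Gamma_N$ and $|\nabla_ag|\le\lambda/N\le1$ for $a\in\mc B_N$. Expanding the exponentials and applying \eqref{ibp} to $v_a=c_aN\nabla_ag$, we get
\begin{equation}\label{drift}
N^{-d}\big|m[e^{-g}\mc L_Ne^g]\big|\le C\lambda(1+\mc F(m))^{1/2}+C\lambda^2 .
\end{equation}

Call $\gamma$ \emph{$(\ve_0,K)$-regular} if it is Lipschitz, equals $b$ near $\partial\Omega$, has values in $[\ve_0,1-\ve_0]$, and satisfies
$$
\limsup_{N\to\infty}N^{2-d}\sum_{(x,i)\in\mc B_N}\big[\gamma((x+e_i)/N)-\gamma(x/N)\big]^2\le K .
$$
The function $b$ itself is regular. For a regular $\gamma$ put
$$
\xi_a(\eta)=\log\frac{\nu_\gamma(\eta)r_a(\eta)}{\nu_\gamma(\eta^a)r_a(\eta^a)},\qquad\varkappa_a(\eta)=\big\{\nu_\gamma(\eta)r_a(\eta)\,\nu_\gamma(\eta^a)r_a(\eta^a)\big\}^{1/2}.
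$$
For large $N$ we have $\xi_a=0$ if $a\in\Gamma_N$, $|\xi_a|\le1$, and $N^2\sum_a\|\xi_a\|_\infty^2\le C_{\ve_0,K}N^d$. The weight $\varkappa_a$ is comparable to $N^2\nu_\gamma$ for bonds and to $\kappa_N\nu_\gamma$ for sites, with constants depending on $\ve_0$.

\begin{lemma}\label{powers}
{\rm(i)} If $f=m/\nu$ and $0<\theta<1$, then
$$
N^{-d}\nu[f^{1-\theta}\mc L_Nf^\theta]\le C_\theta-C_\theta^{-1}\mc F(m).
$$
{\rm(ii)} If $\gamma$ is $(\ve_0,K)$-regular, $f=\mu_N/\nu_\gamma$ and $|\theta|\le1/2$, then
$$
\mc D_\gamma(f^{\theta/2})\le C_{\ve_0,K}\,\theta^2N^d\nu_\gamma[f^\theta].
$$
\end{lemma}

\begin{proof}
By continuity we may assume $f>0$. Given $a$ and $\eta$, write $f(\eta)=Ae^{-s}$ and $f(\eta^a)=Ae^s$. Symmetrizing under $\eta\leftrightarrow\eta^a$ gives, for real $p,q$,
\begin{equation}\label{sym}
\nu_\gamma[f^p\mc L_Nf^q]=-2\sum_{a,\eta}\varkappa_aA^{p+q}\sinh(qs)\sinh(ps-\xi_a/2).
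\end{equation}
If $p,q$ range in a compact subset of $(0,\infty)$, $p+q\ge1$ and $|\xi|\le1$, then
\begin{equation}\label{elem}
\sinh(qs)\sinh(ps-\xi/2)\ge C^{-1}\sinh^2(s/2)-C\xi^2 .
\end{equation}
Indeed, if $p|s|\ge|\xi|$, the left side is at least $C^{-1}\sinh(q|s|)\sinh(p|s|)$. Otherwise all terms are $O(\xi^2)$. Also $2A^\theta\le f^\theta(\eta)+f^\theta(\eta^a)$, whence
$$
\sum_{a,\eta}\varkappa_aA^\theta\xi_a^2\le C_{\ve_0,K}N^d\nu_\gamma[f^\theta]\qquad\text{for all real }\theta .
$$

For (i), take $\gamma=b$ and $(p,q)=(1-\theta,\theta)$, and use $(\nabla_a\sqrt f)^2=4A\sinh^2(s/2)$.

For (ii), stationarity gives $\nu_\gamma[f\mc L_Nf^{\theta-1}]=0$. By \eqref{sym}, and by \eqref{elem} with $(p,q)=(1,1-\theta)$,
$$
\sum_{a,\eta}\varkappa_aA^\theta\sinh^2(s/2)\le C_{\ve_0,K}N^d\nu_\gamma[f^\theta].
$$
Finally, $(\nabla_af^{\theta/2})^2=4A^\theta\sinh^2(\theta s/2)\le4\theta^2A^\theta\sinh^2(s/2)$.
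\end{proof}

\subsection{Local equilibrium}

Put $U_\gamma(\rho)=-\int_\Omega\{\rho\log\gamma+(1-\rho)\log(1-\gamma)\}$ and $S(\rho|\gamma)=U_\gamma(\rho)-S(\rho)$. We have
\begin{equation}\label{pinsker}
2\|\rho-\gamma\|_2^2\le S(\rho|\gamma)\le\int_\Omega\frac{(\rho-\gamma)^2}{\chi(\gamma)} .
\end{equation}
We use Yau's logarithmic Sobolev inequality \cite{Yau}. If $u$ is the uniform measure on the configurations of a cube of side $L$ with a given number of particles, then $H(fu|u)\le CL^2\sum_au[(\nabla_a\sqrt f)^2]$ for every density $f$. The sum runs over the bonds of the cube, and $C$ depends only on $d$.

\begin{lemma}\label{loc}
Assume that $m_N$ concentrates on $\rho$ and that $\mc F(m_N)\le K$. Then:
\begin{itemize}
\item[\rm(i)] $\rho-b\in H^1_0(\Omega)$ and $\|\nabla\rho\|_2^2\le C(1+K)$;
\item[\rm(ii)] $N^{-d}H(m_N|\nu_\gamma)\to S(\rho|\gamma)$ for every continuous $\gamma:\overline\Omega\to(0,1)$;
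\item[\rm(iii)] for every local function $h$ and every $\phi\in C_c(\Omega)$,
$$
N^{-d}\sum_x\phi(x/N)\,m_N[\tau_xh]\to\int_\Omega\phi(u)\,\nu_{\rho(u)}[h]\,du .
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $v_x=m_N[\eta(x)]-b(x/N)$ on $\Omega_N$ and $v_x=0$ elsewhere. By \eqref{flat} and \eqref{odd},
$$
N^{2-d}\sum_{(x,i)\in\mc B_N}(v_{x+e_i}-v_x)^2\le C(1+K).
$$
Let $f=m_N/\nu$. For $x\in\Gamma_N$ we have $|v_x|\le C\nu[|\nabla_xf|]$, so $v_x^2\le C\nu[(\nabla_x\sqrt f)^2]$. Thus $\sum_{\Gamma_N}v_x^2\le CKN^d/\kappa_N=o(N^{d-1})$, and $N^{1-d}\sum_{\Gamma_N}|v_x|\to0$. A summation by parts now gives
$$
\Big|\int_\Omega(\rho-b)\,\partial_i\phi\Big|\le C(1+K)^{1/2}\|\phi\|_2\qquad\text{for all }\phi\in C_c^\infty(\bb A).
$$
So the extension of $\rho-b$ by zero is in $H^1(\bb A)$. As $\partial\Omega$ is Lipschitz, (i) follows.

(ii) It suffices to show that the Shannon entropy of $m_N$, divided by $N^d$, tends to $S(\rho)$. Consider the cubes $B$ of a grid of mesh $\ve$ whose closures lie in $\Omega$. In each $NB$ choose a lattice cube of side $L=\lfloor\ve N\rfloor$, and let $n_B$ be its number of particles. Let $\mc G$ be generated by the $n_B$ and by the occupations of the remaining sites.

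The Shannon entropy is the sum of three terms. The first is the entropy of the restriction of $m_N$ to $\mc G$, which is at most $o_\ve(1)N^d$ for large $N$. The second is $\sum_Bm_N[\log\binom{L^d}{n_B}]$. Divided by $N^d$, it tends to $\sum_B|B|\,\mathfrak s(\rho_B)$, where $\rho_B$ is the mean of $\rho$ on $B$. The third is minus the mean relative entropy of $m_N(\cdot|\mc G)$ with respect to the uniform conditional law. By Yau's inequality, tensorization and \eqref{flat}, its modulus is at most $C\ve^2(1+K)N^d$. Let $N\to\infty$ and then $\ve\downarrow0$.

(iii) Let $M=N^{-d}\sum_x\phi(x/N)\tau_xh$. Flipping one site changes $M$ by at most $C_{\phi,h}N^{-d}$. The bounded differences inequality and the entropy inequality give
$$
|m_N[M]-\nu_\gamma[M]|^2\le C_{\phi,h}N^{-d}H(m_N|\nu_\gamma),
$$
with a constant independent of $\gamma$. Moreover $\nu_\gamma[M]\to\int\phi\,\nu_{\gamma(u)}[h]\,du$. By (ii) and \eqref{pinsker}, it remains to find continuous $\gamma$ with $S(\rho|\gamma)$ arbitrarily small. The profile $\gamma_\ve=(1-\ve)\rho+\ve/2$ has $S(\rho|\gamma_\ve)\le-|\Omega|\log(1-\ve)$. Approximate it almost everywhere by continuous functions with values in $[\ve/2,1-\ve/2]$.
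\end{proof}

\subsection{The stationary density}

We turn to the concentration estimate. It is essential that its constant does not depend on the Lipschitz norm of $\gamma$. We use Quastel's moving particle lemma \cite[Lemma 5.2]{Q06}. For a product measure on a segment of length $L$ with densities in $[\ve_0,1-\ve_0]$, the mean square variation of a function under the exchange of the two ends is at most $C_{\ve_0}L$ times the sum of its mean square variations under nearest neighbour exchanges.

\begin{proposition}\label{herbst}
Let $\gamma$ be $(\ve_0,K)$-regular. For all large $N$ and every probability measure $m$, with $h=N^{-d}H(m|\nu_\gamma)$,
$$
N^{-d}\big|H(m|\mu_N)-H(\nu_\gamma|\mu_N)\big|\le C_{\ve_0,K}\big(h+\sqrt h\big).
$$
\end{proposition}

\begin{proof}
In this proof constants depend on $\ve_0$ and $K$. We first derive a logarithmic Sobolev inequality (cf.\ \cite{GJMM} for $d=1$). For $x\in\Omega_N$, let $y(x)$ be the first site of $\Gamma_N$ met from $x$ in the direction $e_1$. The flip at $x$ is obtained by exchanging $x$ and $y(x)$, flipping $y(x)$, and exchanging again. Each of these operations changes $\nu_\gamma$ by a bounded factor. Hence
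$$
\nu_\gamma[(\nabla_x\psi)^2]\le CN\sum_{a\subset[x,y(x)]}\nu_\gamma[(\nabla_a\psi)^2]+C\nu_\gamma[(\nabla_{y(x)}\psi)^2].
$$
Each bond and each boundary site is used for at most $CN$ sites $x$, and $\kappa_N\ge N$. Tensorizing the two point logarithmic Sobolev inequality, we get
$$
\nu_\gamma\Big[\psi^2\log\frac{\psi^2}{\nu_\gamma[\psi^2]}\Big]\le C\sum_x\nu_\gamma[(\nabla_x\psi)^2]\le C\mc D_\gamma(\psi).
$$

Let $g=\log(\mu_N/\nu_\gamma)$ and $\Xi(\theta)=\log\nu_\gamma[e^{\theta g}]$. Take $\psi=e^{\theta g/2}$ and use Lemma \ref{powers}(ii). This gives $\theta\Xi'(\theta)-\Xi(\theta)\le C\theta^2N^d$ for $|\theta|\le1/2$. Integrating, $\Xi(\theta)\le\theta\nu_\gamma[g]+C\theta^2N^d$. By the entropy inequality,
$$
\theta\,(m[g]-\nu_\gamma[g])\le N^d(h+C\theta^2),\qquad|\theta|\le1/2 .
$$
Optimize over $\theta$ of either sign, and note that $H(m|\mu_N)=H(m|\nu_\gamma)-m[g]$.
\end{proof}

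\section{The Nongradient Estimate}

\subsection{Closed forms and cycles}

Fix $0<r<1$. Let $\mc H_r$ be the space of $\omega\in L^2(\nu_r)^d$ such that $\omega_i$ is odd under $(0,i)$, and write $\omega_{(x,i)}=\tau_x\omega_i$. Given bonds $a_1,\dots,a_n$, let $T_l$ be the map which performs the exchanges $a_1,\dots,a_l$ in this order, with $T_0$ the identity. The form $\omega$ is \emph{closed} if, for every such sequence, $\sum_l\omega_{a_l}(T_{l-1}\eta)=0$ for almost every $\eta$ with $T_n\eta=\eta$. Varadhan's theorem states that every closed form is a limit in $\mc H_r$ of forms $w^p+\dd f$, with $p\in\bb R^d$ and $f$ local; see \cite[Section 4]{FUY} or \cite[Theorem 2]{BS}.

A \emph{cycle} is a family $z=(z_a)$ of local functions indexed by the bonds of $\bb Z^d$, only finitely many of them nonzero, such that $z_a$ is odd under $a$ and $\sum_az_a=0$. Its \emph{germ} $Z$ is given by $Z_i=\sum_x\tau_{-x}z_{(x,i)}$.

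\begin{lemma}\label{cycles}
Let $F$ be a $\delta$-corrector and let $\omega^p$ be as in {\rm(D2)}. There are cycles $z^1,\dots,z^n$ and continuous functions $\zeta_l:[0,1]\to\bb R^d$ such that, for all $p,q\in\bb R^d$ and $r\in[0,1]$,
\begin{gather*}
\Big\|c\omega^p-w^{D(r)p}-\sum_l(\zeta_l(r)\cdot p)Z^l\Big\|_r\le C\delta|p|,\\
\big|\<c\omega^p,w^q\>_r-q\cdot\sigma(r)p\big|\le C\delta|p||q| .
\end{gather*}
\end{lemma}

\begin{proof}
Fix $0<r<1$. We first check that a form $\omega\in\mc H_r$ orthogonal to all germs is closed. Take bonds $a_1,\dots,a_n$ and a local function $u$ vanishing outside $\{T_n\eta=\eta\}$. The function $u\circ T_{l-1}^{-1}-u\circ T_l^{-1}$ is odd under $a_l$, and these functions add up to $u-u\circ T_n^{-1}=0$. They thus define a cycle, whose germ satisfies
$$
0=\<\omega,Z\>_r=2\,\nu_r\Big[u\sum_l\omega_{a_l}\circ T_{l-1}\Big].
$$
Since $u$ is arbitrary, $\omega$ is closed.

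Let $\omega_*^p$ minimize $\<c\omega,\omega\>_r$ in the closure of $\{w^p+\dd f\}$. Then $\<c\omega_*^p,\dd f\>_r=0$ for all $f$, and $\<c\omega^p_*,w^q\>_r=q\cdot\sigma(r)p$. By (D2) and Pythagoras' theorem, $\|\omega^p-\omega_*^p\|_r\le C\delta|p|$. This proves the second bound.

Next, $\<w^{D(r)p},w^q\>_r=2\chi(r)\,q\cdot D(r)p=q\cdot\sigma(r)p$. By translation invariance,
$$
\<w^q,\dd f\>_r=-2\sum_iq_i\sum_x\nu_r\big[(\eta(0)-\eta(e_i))\,\tau_xf\big]=0 .
$$
By Varadhan's theorem, $c\omega_*^p-w^{D(r)p}$ is therefore orthogonal to all closed forms. By the first paragraph it is a limit of germs.

Hence, for each $i$ and $r$, there is a germ $Z$ with $\|c\omega^{e_i}-w^{D(r)e_i}-Z\|_r<C\delta$. For $r=0,1$ this holds with $Z=0$, since odd functions vanish at constant configurations. The norm is continuous in $r$, so the same $Z$ works in a neighbourhood of $r$. A partition of unity on $[0,1]$ and linearity in $p$ conclude the proof.
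\end{proof}

\subsection{Laws with bounded entropy}

Fix $T>0$. We consider laws $Q$ of paths $[0,T]\to X_N$ with bounded density with respect to $\bb P_{\mu_N}$. Their time marginals $m_t$ are Lipschitz in $t$. Put $\mc A(Q)=N^{-d}H(Q|\bb P_{m_0})$. By the chain rule for the entropy, $\mc A(Q)\le N^{-d}H(Q|\bb P_m)$ for every $m$.

For a function $g_t(\eta)$ which is Lipschitz in time, let
$$
M^g_{s,t}=\exp\Big\{g_t(\eta_t)-g_s(\eta_s)-\int_s^t\big(\partial_{t'}g+e^{-g}\mc L_Ne^g\big)(t',\eta_{t'})\,dt'\Big\},
$$
and $\Lambda_Q^{s,t}(g)=N^{-d}Q[\log M^g_{s,t}]$. Under $\bb P_{m_0}$, the variable $M^g_{s,t}$ has conditional mean one given the path up to time $s$. The entropy inequality thus gives
\begin{equation}\label{dual}
\Lambda_Q^{s,t}(g)\le\mc A(Q),\qquad\Lambda_Q^{0,s}(g)+\Lambda_Q^{s,T}(g')\le\mc A(Q).
\end{equation}
Take $g'_t=\theta\log(f_t+\ve)$, where $f_t=m_t/\nu$ and $0<\theta<1$, and let $\ve\downarrow0$. The term containing $\partial_tg'$ is the increment of $\theta\nu[f_t-\ve\log(f_t+\ve)]$, which tends to zero. By bounded convergence and Lemma \ref{powers}(i),
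\begin{multline}\label{entropy}
\Lambda_Q^{0,s}(g)+\frac\theta{N^d}\big\{H(m_T|\nu)-H(m_s|\nu)\big\}+\frac1{C_\theta}\int_s^T\mc F(m_t)\,dt\\
\le\mc A(Q)+C_\theta(T-s).
\end{multline}
In particular,
\begin{equation}\label{fisher}
\int_0^T\mc F(m_t)\,dt\le C\big(1+T+\mc A(Q)\big).
\end{equation}

For a test function $G$ and a corrector $F$, put
$$
g^{G,F}_t(\eta)=\sum_xG_t(x/N)\eta(x)+\frac1N\sum_x\nabla G_t(x/N)\cdot\tau_xF(\eta).
$$
Let $\mc T$ be the set of rational multiples of $T$ in $[0,T]$.

\begin{proposition}\label{key}
Let $Q_N$ be laws with $\limsup\mc A(Q_N)\le A<\infty$, whose marginals $m_t^N$ concentrate on some $\rho_t$ for each $t\in\mc T$. Then $\rho$ extends to a path in $\mc E_T$, the measures $m^N_t$ concentrate on $\rho_t$ for every $t$, and $\iint|\nabla\rho|^2\le C_T(1+A)$. If $F$ is a $\delta$-corrector with $\delta\le1$, then for $0<s\le T$,
\begin{equation}\label{keyest}
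\limsup_{N\to\infty}\big|\Lambda_{Q_N}^{0,s}(g^{G,F})-J_{G,s}(\rho)\big|\le C_{G,T}\,\delta\,(1+A)^{1/2}.
\end{equation}
In particular, $I_T(\rho)\le A$.
\end{proposition}

\begin{proof}
Let $\phi\in C_c^\infty(\Omega)$, and let $\Psi$ be $\<\pi^N,\phi\>$ or its square. Apply the first bound in \eqref{dual} to $g=\pm(t-s)^{-1/2}N^d\Psi$. By \eqref{drift} and \eqref{fisher},
$$
\limsup_{N\to\infty}\big|m_t^N[\Psi]-m^N_s[\Psi]\big|\le C_{\phi,A,T}\sqrt{t-s}.
$$
So $\rho$ extends to a weakly continuous path. The first two moments of $\<\pi^N,\phi\>$ converge to $\<\rho_t,\phi\>$ and its square for every $t$, which gives the concentration. By \eqref{fisher}, Fatou's lemma and Lemma \ref{loc}(i), $\rho\in\mc E_T$ and the energy bound holds.

For a local $h$ and $\phi\in C_c([0,T]\times\Omega)$ we have
\begin{equation}\label{repl}
\int_0^sN^{-d}\sum_x\phi_t(x/N)\,m_t^N[\tau_xh]\,dt\to\int_0^s\!\!\int_\Omega\phi\,\nu_\rho[h].
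\end{equation}
Indeed, the difference of the two time integrands is bounded. Multiplied by the indicator of $\{\mc F(m_t^N)\le K\}$, it tends to zero for each $t$ by Lemma \ref{loc}(iii). The remaining times have measure $O(1/K)$ by \eqref{fisher}.

We prove \eqref{keyest} for $s=T$, the other cases being identical. Let $g=g^{G,F}$. The terms of $\Lambda_{Q_N}^{0,T}(g)$ which do not involve $\mc L_N$ converge to $\ell_G(\rho)$. Since $G$ has compact support, only bonds far from $\Gamma_N$ contribute to $e^{-g}\mc L_Ne^g$. For $a=(x,i)$,
$$
N\nabla_ag=\tau_x\omega_i^p+O(1/N),\qquad p=\nabla G_t(x/N).
$$
Expanding the exponentials and using \eqref{repl}, we find
\begin{multline*}
N^{-d}\int_0^Tm^N_t[e^{-g}\mc L_Ne^g]\,dt\\
=R_N+\iint\Big\{\frac12\<c\omega^{\nabla G},\omega^{\nabla G}\>_\rho+\<c\omega^{\nabla G},w^E\>_\rho\Big\}+o(1),
\end{multline*}
where $R_N=N^{1-d}\int_0^T\sum_am_t^N[c_aN\nabla_ag]\,dt$. By (D2) and Lemma \ref{cycles}, the double integral is within $C_{G,T}\delta$ of $\iint\nabla G\cdot\sigma(\rho)(\frac12\nabla G+E)$.

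It remains to compare $R_N$ with $-\iint\nabla G\cdot D(\rho)\nabla\rho$. By Lemma \ref{cycles} and density in $L^2$, there are a vector field $q$ and functions $\alpha_l$, smooth with compact support in $[0,T]\times\Omega$, such that
$$
\iint|q-D(\rho)\nabla G|^2+\iint\Big\|c\omega^{\nabla G}-w^q-\sum_l\alpha_lZ^l\Big\|_\rho^2\le C_{G,T}\delta^2 .
$$
For $a=(x,i)$ define
\begin{gather*}
\hat z_a=\sum_{l,y}\alpha_l(t,y/N)\,\tau_yz^l_{(x-y,i)},\\
v_a=c_aN\nabla_ag-q_i(t,x/N)[\eta(x)-\eta(x+e_i)]-\hat z_a .
\end{gather*}
Then $\sum_a\hat z_a=0$ exactly, and $\hat z_a=\sum_l\alpha_l(t,x/N)\tau_xZ_i^l+O(1/N)$. The function $v_a$ is odd under $a$, and \eqref{repl} yields
$$
\limsup_{N\to\infty}N^{-d}\int_0^T\sum_am_t^N[v_a^2]\,dt\le C_{G,T}\delta^2 .
$$
By \eqref{ibp} and \eqref{fisher}, the $v_a$ contribute at most $C_{G,T}\delta(1+A)^{1/2}$ to $R_N$ in the limit. After a summation by parts, the contribution of the terms containing $q$ converges to $\iint\rho\dv q=-\iint q\cdot\nabla\rho$. By the energy bound, this is within $C_{G,T}\delta(1+A)^{1/2}$ of $-\iint\nabla G\cdot D(\rho)\nabla\rho$. This proves \eqref{keyest}. The last assertion follows from \eqref{dual} on letting $\delta\downarrow0$.
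\end{proof}

The concentration hypothesis can be arranged at a negligible cost. Let $Q'_N$ be any sequence of laws. Along a subsequence, the law of $(\pi^N(\eta_t))_{t\in\mc T}$ converges to some $P$ on the compact metrizable space $\bb D^{\mc T}$. Let $\rho$ be a point of the support of $P$. Taking neighbourhoods of $\rho$ which shrink slowly enough, we obtain events $B_N$ such that $Q_N'(B_N)\ge1/N$ and the marginals of $Q_N=Q'_N(\cdot|B_N)$ concentrate on $\rho_t$ for $t\in\mc T$. We call $Q_N$ a \emph{localization} of $Q'_N$ at $\rho$. If the marginals of $Q'_N$ at a time $t\in\mc T$ concentrate on a profile, then $\rho_t$ is that profile.

\begin{corollary}\label{hydro}
{\rm(i)} If $\pi^N(\eta^N)\to\vartheta$, there is a unique weak solution $\rho$ with $\rho_0=\vartheta$. For each $t$, the law of $\eta_t$ under $\bb P_{\delta_{\eta^N}}$ concentrates on $\rho_t$.

{\rm(ii)} $\mu_N$ concentrates on $\bar\rho$.
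\end{corollary}

\begin{proof}
A localization $Q_N$ of laws of the form $\bb P_{m_N}$ has $\mc A(Q_N)\le N^{-d}\log N$. By Proposition \ref{key}, every point of the support of $P$ is then the restriction of a weak solution.

In case (i), Lemma \ref{stab} shows that $P$ is a Dirac mass. Proposition \ref{key} then applies to the laws $\bb P_{\delta_{\eta^N}}$ themselves.

In case (ii), let $\vartheta$ be in the support of a limit point of $\mu_N\circ(\pi^N)^{-1}$. By stationarity and compactness, for each $T\ge3$ there is a point $\rho$ in the support of a corresponding $P$ with $\rho_T=\vartheta$. By Lemmas \ref{stab} and \ref{relax},
$$
\|\vartheta-\bar\rho\|_1\le\frac1T\int_0^T\|\rho_t-\bar\rho\|_1\,dt\le\frac C{\log T}.
$$
Hence $\vartheta=\bar\rho$.
\end{proof}

\section{Large Deviations}

Put $W_N(\eta)=-N^{-d}\log\mu_N(\eta)$. Apply Proposition \ref{herbst} with $\gamma=b$, first to $m=\mu_N$ and then to $m=\delta_\eta$. This shows that $0\le W_N\le C$.

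Fix a subsequence and configurations $\eta^N$ with $\pi^N(\eta^N)\to\vartheta$ and $W_N(\eta^N)\to W$. We shall prove that
\begin{equation}\label{goal}
W=V(\vartheta)+S(\vartheta).
\end{equation}
We pass freely to further subsequences. Note that $N^{-d}H(\delta_{\eta^N}|\nu)\to U_b(\vartheta)$.

\subsection{Lower Bound}

Here we bound $\mu_N(\eta^N)$ from below, that is, we show $W\le V(\vartheta)+S(\vartheta)$. The first step produces measures in local equilibrium with nearly optimal entropy.

\begin{lemma}\label{steer}
Let $V(\varrho)<\infty$ and $\ve>0$. Every subsequence has a further subsequence along which there are measures $m'_N$, concentrating on a profile $\varrho'$, such that
$$
\|\varrho'-\varrho\|_2\le\ve,\qquad\sup_N\mc F(m'_N)<\infty,\qquad\limsup_{N\to\infty}N^{-d}H(m'_N|\mu_N)\le V(\varrho)+\ve .
$$
\end{lemma}

\begin{proof}
By Lemma \ref{blend} with a small constant $\alpha$, there is a path $\rho^*\in\mc E_T$, bounded away from $0$ and $1$, with
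$$
\rho_0^*=\bar\rho,\qquad\|\rho_T^*-\varrho\|_2\le\ve/3,\qquad I_T(\rho^*)\le V(\varrho)+\ve/2 .
$$
Let $k$ be its minimizer in \eqref{riesz}. For $0<\delta<1$ choose a test function $G$ with $\iint|\nabla G-k|^2\le\delta^2$. Let $F$ be a $\delta'$-corrector, with $\delta'\le1$ to be chosen, and let $g=g^{G,F}$.

Let $Q_N$ be a localization of the law $M^g_{0,T}\,\bb P_{\mu_N}$ at some $\rho$. That law has initial marginal $\mu_N$, so $\rho_0=\bar\rho$ by Corollary \ref{hydro}. Moreover,
$$
\mc A(Q_N)\le N^{-d}H(Q_N|\bb P_{\mu_N})\le\Lambda_{Q_N}^{0,T}(g)+N^{-d}\log N .
$$
By \eqref{drift} and \eqref{fisher}, the right side is at most $C_{G,F,T}(1+\mc A(Q_N))^{1/2}$. Hence $A=\limsup N^{-d}H(Q_N|\bb P_{\mu_N})$ is finite, and Proposition \ref{key} gives
$$
I_T(\rho)\le A\le J_{G,T}(\rho)+C_{G,T}\,\delta'(1+A)^{1/2}.
$$
The energy bound gives $J_{G,T}(\rho)\le C_{G,T}(1+A)^{1/2}$, so $A$ is bounded independently of $F$. We may therefore choose $\delta'$ so that
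\begin{equation}\label{almost}
I_T(\rho)\le A\le J_{G,T}(\rho)+\delta^2 .
\end{equation}

Thus $J_{G+G',T}(\rho)-J_{G,T}(\rho)\le\delta^2$ for all test functions $G'$. By Riesz's theorem and the choice of $G$,
$$
\partial_t\rho+\dv\big(j(\rho)+\sigma(\rho)k+z\big)=0,\qquad\iint|z|^2\le C\delta^2 .
$$
Lemma \ref{stab}, with its parameter equal to $\delta$, shows that $\sup_t\|\rho_t-\rho_t^*\|_1\to0$ as $\delta\downarrow0$. Consequently
$$
J_{G,T}(\rho)=\iint\big(\sigma(\rho)k+z\big)\cdot\nabla G-\frac12\iint\nabla G\cdot\sigma(\rho)\nabla G\ \longrightarrow\ I_T(\rho^*).
$$
Fix $\delta$ so small that $\sup_t\|\rho_t-\rho_t^*\|_2\le\ve/3$ and, by \eqref{almost}, $A\le V(\varrho)+\ve$. By \eqref{fisher} and Fatou's lemma, there is a time $t$ with $\|\rho^*_t-\rho_T^*\|_2\le\ve/3$ and $\liminf\mc F(m_t^N)<\infty$. Take $m_N'=m_t^N$ along a suitable subsequence. By stationarity, $H(m_t^N|\mu_N)\le H(Q_N|\bb P_{\mu_N})$.
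\end{proof}

We may assume $V(\vartheta)<\infty$. Let $m_t^N$ be the law at time $t\le1$ of the process started from $\eta^N$. It concentrates on $\rho_t$, where $\rho$ is the weak solution starting from $\vartheta$. By concatenation, $V(\rho_t)\le V(\vartheta)$.

Let $f=\mu_N/\nu$, and define $\xi_a$ with $\gamma=b$. By the inequality $\log x\le x-1$ and stationarity,
$$
\mc L_N\log f(\eta)-\sum_ar_a(\eta)\xi_a(\eta)=\sum_ar_a(\eta)\log\frac{\mu_N(\eta^a)r_a(\eta^a)}{\mu_N(\eta)r_a(\eta)}\le0 .
$$
The function $\xi_a$ vanishes for sites. For bonds it is odd under $a$ and of order $1/N$. By \eqref{ibp}, $m[\mc L_N\log f]\le CN^d(1+\mc F(m))^{1/2}$ for every $m$. Integrating in time and using \eqref{fisher}, we get $m^N_\tau[\log f]-\log f(\eta^N)\le CN^d\sqrt\tau$. This reads
\begin{equation}\label{onestep}
W_N(\eta^N)\le N^{-d}\big\{H(m_\tau^N|\mu_N)-H(m_\tau^N|\nu)+H(\delta_{\eta^N}|\nu)\big\}+C\sqrt\tau .
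\end{equation}

For almost every $\tau\in(0,1)$ there is a subsequence along which $\mc F(m_\tau^N)$ is bounded. Fix such a $\tau$ and such a subsequence. By Lemmas \ref{pos} and \ref{loc}, $\rho_\tau-b\in H_0^1(\Omega)$, and both $\rho_\tau$ and $b$ have values in $[\ve_0,1-\ve_0]$ for some $\ve_0>0$. Take $\phi_n\in C_c^\infty(\Omega)$ converging to $\rho_\tau-b$ in $H^1$, and let $\gamma_n$ be the truncation of $b+\phi_n$ to $[\ve_0,1-\ve_0]$. Then $\gamma_n\to\rho_\tau$ in $L^2$. Since truncation does not increase discrete gradients, the $\gamma_n$ are $(\ve_0,K)$-regular with $K$ independent of $n$.

For each $n$, apply Lemma \ref{steer} with $\varrho=\rho_\tau$ and $\ve=1/n$, to obtain $m_N'$ and $\varrho'_n$. By Lemma \ref{loc}(ii), the entropies of $m_\tau^N$ and $m_N'$ relative to $\nu_{\gamma_n}$, divided by $N^d$, tend to $S(\rho_\tau|\gamma_n)$ and $S(\varrho_n'|\gamma_n)$. Both limits vanish as $n\to\infty$, by \eqref{pinsker}. Proposition \ref{herbst}, applied to both measures, gives
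$$
\limsup_{N\to\infty}N^{-d}H(m_\tau^N|\mu_N)\le\limsup_{N\to\infty}N^{-d}H(m_N'|\mu_N)+o_n(1)\le V(\vartheta)+o_n(1)
$$
along the subsequence of Lemma \ref{steer}. Insert this in \eqref{onestep}, use Lemma \ref{loc}(ii) with $\gamma=b$, and let $n\to\infty$:
$$
W\le V(\vartheta)+S(\rho_\tau)-U_b(\rho_\tau)+U_b(\vartheta)+C\sqrt\tau .
$$
As $\tau\downarrow0$, $\rho_\tau\to\vartheta$ in the $L^2$ norm. Hence $W\le V(\vartheta)+S(\vartheta)$.

\subsection{Upper Bound}

We now show $W\ge V(\vartheta)+S(\vartheta)$. Fix $T\ge3$, and let $Q_N$ be a localization of $\bb P_{\mu_N}(\,\cdot\,|\,\eta_T=\eta^N)$ at some $\rho$. Its density with respect to $\bb P_{\mu_N}$ is at most $N/\mu_N(\eta^N)$, so $\limsup\mc A(Q_N)\le W$. By Proposition \ref{key}, $\rho\in\mc E_T$, $\rho_T=\vartheta$ and $I_T(\rho)\le W$. In particular, $\rho$ is continuous in the $L^2$ norm.

For almost every $s<T$, the sequence $\mc F(m_s^N)$ is bounded along a subsequence. Along it, $N^{-d}H(m_s^N|\nu)\to U_b(\rho_s)-S(\rho_s)$ by Lemma \ref{loc}(ii). On the other hand $m_T^N=\delta_{\eta^N}$. Apply \eqref{entropy} with $g=g^{G,F}$, use \eqref{keyest}, and let $\delta\downarrow0$:
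$$
J_{G,s}(\rho)+\theta\big\{U_b(\vartheta)-U_b(\rho_s)+S(\rho_s)\big\}\le W+C_\theta(T-s).
$$
Let $s\uparrow T$, then $\theta\uparrow1$, and take the supremum over $G$. We obtain $I_T(\rho)+S(\vartheta)\le W$. By Proposition \ref{long},
$$
V(\vartheta)+S(\vartheta)\le W+C\,\frac{1+W}{\log T}.
$$
Letting $T\to\infty$ completes the proof of \eqref{goal}.

\begin{proof}[\bf Proof of Theorem \ref{main}]
Put $\Phi=V+S$. Since $W_N$ is bounded, \eqref{goal} shows that, along any subsequence,
\begin{equation}\label{conv}
\pi^N(\eta^N)\to\vartheta\quad\Longrightarrow\quad W_N(\eta^N)\to\Phi(\vartheta).
\end{equation}
Every $\vartheta\in\bb D$ is such a limit along the full sequence, so $\Phi$ is bounded.

Let $\vartheta_n\to\vartheta$ in $\bb D$. By \eqref{conv}, we can choose $N_n\uparrow\infty$ and $\eta^n\in X_{N_n}$ such that $\pi^{N_n}(\eta^n)$ is within distance $1/n$ of $\vartheta_n$ and $|W_{N_n}(\eta^n)-\Phi(\vartheta_n)|\le1/n$. Applying \eqref{conv} again gives $\Phi(\vartheta_n)\to\Phi(\vartheta)$. Thus $\Phi$ is continuous.

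Continuity, \eqref{conv} and the compactness of $\bb D$ imply
$$
\max_{\eta\in X_N}\big|W_N(\eta)-\Phi(\pi^N(\eta))\big|\to0 .
$$
Finally, $\pi^N(\eta)$ takes only the values $0$ and $1$, so $S(\pi^N(\eta))=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{ldp}]
By Theorem \ref{main}, the density of $\mu_N$ with respect to the uniform measure is
$$
\exp\big\{N^d\big[\,|\Omega|\log2-(V+S)(\pi^N)+o(1)\big]\big\},
$$
uniformly on $X_N$, and $V+S$ is bounded and continuous. The second assertion thus follows from Varadhan's lemma. Under the uniform measure the occupation variables are independent, and $\pi^N$ satisfies the classical large deviation principle with good rate function $|\Omega|\log2-S$. Taking $Y_N$ constant gives the first assertion.
\end{proof}

\end{document}
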